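# Totally nonnegative Schubert varieties dual to admissible sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feigin, Lanini and Pütz showed that the cell poset of the juggling variety $X(k,n)$ is the reverse of that of the totally nonnegative Grassmannian. This poset is the admissible set of a minuscule coweight in type A. We extend the duality to every simple group and every dominant coweight $\mu$. We define the totally nonnegative part of a product of Schubert varieties in affine Grassmannians. We prove that it is a regular CW complex, homeomorphic to a closed ball, whose face poset is the reverse of $\mathrm{Adm}(\mu)$. The proof rests on a real-rootedness theorem for generalized minors of totally nonnegative loops. As a special case, Fraser's cyclic symmetry loci are regular CW complexes.

## 1. Introduction

### 1.1. Previous results

Let $G$ be a split adjoint simple group over $\mathbb R$, with Weyl group $W$ and extended affine Weyl group $\widetilde W$. For a dominant coweight $\mu$, the *admissible set* is
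$$\mathrm{Adm}(\mu)=\{f\in\widetilde W: f\le t_\lambda\text{ for some }\lambda\in W\mu\}.$$
It is the cell poset of the union $\mathcal A_\mu$ of the corresponding Schubert cells in the affine flag variety. For $G=PGL_n$, the juggling variety $X(k,n)$ is $\mathcal A_{\varpi_k^\vee}$, and the quiver Grassmannian $X(k,n,\omega)$ of [FLP2] is $\mathcal A_{\omega\varpi_k^\vee}$.

The main theorem of [FLP1] says that the cell poset of $X(k,n)$ is the reverse of that of $\mathrm{Gr}(k,n)_{\ge0}$. The introduction of [FLP2] asks for totally nonnegative spaces dual to $X(k,n,\omega)$. The best results I know in this direction are the following.

* **Minuscule $\mu$.** He and Lam [HL], extending [KLS], identified $\mathrm{Adm}(\mu)$ with the reversed cell poset of $(G/P)_{\ge0}$. Galashin, Karp and Lam [GKL2] proved that this space is a regular CW ball. Bao and He [BH2] extended regularity to Kac–Moody flag varieties.
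* **Type A, $\mu=a\varpi_k^\vee+b\varpi_{k+1}^\vee$.** Fraser [Fr] studied the cyclically symmetric points of a totally nonnegative Grassmannian. He gave a cell decomposition, determined the closure order, and showed that the whole locus is a ball. His posets are the reverses of these admissible sets, so his result answers the question of [FLP2] at the level of cells. I know of no earlier proof that his complexes are regular in general.
* **Arbitrary $\mu$.** The augmented admissible set is dual EL-shellable [HY, HSY]. This controls the topology of the abstract poset but gives no totally nonnegative variety. The authors of [HSY] anticipate a connection with total positivity on global Schubert varieties.

We construct the dual space, and prove its regularity, for all $G$ and all $\mu$. We do not use the shellability of admissible sets.

### 1.2. The construction

Groups written without a coefficient ring mean their real points. Fix a pinning $(T,B,B^-,x_i,y_i)_{i\in I}$. Let $\theta$ be the highest root, and choose $x_{\pm\theta}$ coming from a homomorphism $SL_2\to G$. Put
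$$\alpha_0=-\theta,\qquad x_0(a)=x_{-\theta}(at),\qquad y_0(a)=x_\theta(a/t).$$
Let $\mathcal U_{\ge0}\subset G(\mathbb R[t])$ be the monoid generated by the $x_i(a)$ with $i\in I\cup\{0\}$ and $a\ge0$. Its elements lift to the simply connected cover. For $\gamma,\gamma'\in W\varpi_i$, let $\Delta_{\gamma,\gamma'}(g)$ be the coefficient of the extremal vector $v_\gamma$ in $gv_{\gamma'}$, in the $i$-th fundamental representation.

**Theorem 1.** *For each $i\in I$ there is a sign $\varepsilon_i$ with the following property. For all $u\in\mathcal U_{\ge0}$ and $\gamma,\gamma'\in W\varpi_i$, the polynomial $\Delta_{\gamma,\gamma'}(u(t))$ is zero or has all its roots in $-\varepsilon_i\mathbb R_{\ge0}$.*

A *datum* is a finite conjugation-stable set $S\subset\mathbb C^\times$ together with dominant coweights $\mu_z=\mu_{\bar z}$ for $z\in S$. Its *sum* is $\mu=\sum_z\mu_z$. It is *positive* if
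$$\langle\alpha_i,\mu_z\rangle>0\ \Longrightarrow\ z\notin-\varepsilon_i\mathbb R_{>0}\qquad(i\in I,\ z\in S).$$
Every dominant $\mu=\sum m_i\varpi_i^\vee$ is the sum of a positive datum: place $m_i\varpi_i^\vee$ at $z=\varepsilon_i$.

Let $Y$ be the set of real points of the projective variety
$$\prod_{z\in S}\overline{G(\mathbb C[[t-z]])\,(t-z)^{-\mu_z}}\ \subset\ \prod_{z\in S}G(\mathbb C((t-z)))/G(\mathbb C[[t-z]]).$$
Let $p_\mu=((t-z)^{-\mu_z})_z$. The monoid $\mathcal U_{\ge 0}$ acts on $Y$ through its expansions at the points of $S$. Define
$$Y_{\ge0}=\overline{\mathcal U_{\ge0}\,p_\mu}\subset Y,$$
with closure taken in the Euclidean topology.

To stratify $Y$, put $\mathbb K=\mathbb R((t^{-1}))$ and
$$\mathcal I=\{g\in G(\mathbb R[t]):g(0)\in B\},\qquad \mathcal I^-=\{g\in G(\mathbb R[[t^{-1}]]):g(\infty)\in B^-\}.$$
The Birkhoff decomposition is $G(\mathbb K)=\bigsqcup_{f\in\widetilde W}\mathcal I^-\dot f\mathcal I$. We write $t_\lambda\in\widetilde W$ for the class of $t^{-\lambda}$.

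Let $q=\prod_z(1-t/z)$. By the Iwasawa decomposition and the Chinese remainder theorem, each $p\in Y$ is the image of some $A\in G(\mathbb R[t,1/q])$ with $A(0)\in B$. Such a *representative* is unique up to right multiplication by $\mathcal I$. We say that $p$ has *type* $f$ if $A\in\mathcal I^-\dot f\mathcal I$. Let $Y^f$ be the set of points of type $f$, and put $\Pi_f=Y^f\cap Y_{\ge0}$.

### 1.3. The main theorem

**Theorem 2.** *Take any positive datum with sum $\mu$.*

1. *The set $\Pi_f$ is nonempty if and only if $f\in\mathrm{Adm}(\mu)$. In that case it is a connected component of $Y^f$ and is homeomorphic to $\mathbb R_{>0}^{\langle2\rho,\mu\rangle-\ell(f)}$.*
2. *For $f\in\mathrm{Adm}(\mu)$, the closure $\overline{\Pi_f}$ is the union of the $\Pi_g$ with $f\le g\in\mathrm{Adm}(\mu)$.*
3. *Each such $\overline{\Pi_f}$ is a closed ball with interior $\Pi_f$.*

*Thus $Y_{\ge0}$ is a regular CW ball of full dimension in $Y$, and its cell poset is the reverse of that of $\mathcal A_\mu$.*

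In type A one can take $Y$ to be a product of arbitrary Grassmannians $\mathrm{Gr}(k_j,n)$. Section 7 makes this explicit and recovers $\mathrm{Gr}(k,n)_{\ge0}$ and Fraser's loci.

## 2. Preliminaries

Write $\widetilde W=W_{\rm aff}\rtimes\Omega$, where $\Omega$ consists of the elements of length zero. Lifts of elements of $\Omega$ normalize $\mathcal I$ and $\mathcal I^-$. The element $t_\lambda$ acts on the apartment as translation by $\lambda$. The simple affine roots are $\tilde\alpha_i=\alpha_i$ for $i\in I$ and $\tilde\alpha_0=1-\theta$. They are positive on the base alcove $\mathbf a$.

Let $\mathcal U\subset\mathcal I$ and $\mathcal U^-\subset\mathcal I^-$ be the subgroups with unipotent value at $0$ and at $\infty$, respectively. We have $T=T[2]\times T_{>0}$. Put $\dot s_i=x_i(-1)y_i(1)x_i(-1)$.

If $s_if<f$, then $\mathcal I^-\dot s_i\mathcal I^-\dot f\mathcal I=\mathcal I^-\dot s_i\dot f\mathcal I$. Hence
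$$s_if<f\quad\Longrightarrow\quad x_i(1)Y^f\subset Y^{s_if}.\tag{1}$$

### 2.1. The totally nonnegative affine flag variety

Let $\mathcal B=G(\mathbb R[t^{\pm1}])/\mathcal I$. It is also the quotient of $G(\mathbb R((t)))$ by the completion of $\mathcal I$. Let $X_w=\mathcal I\dot w\mathcal I/\mathcal I$, and let $R_{v,w}\subset X_w$ be the part lying in $\mathcal I^-\dot v\mathcal I$. The components of $\mathcal B$ are indexed by $\Omega$, and each is a copy of the affine Kac–Moody flag variety.

Let $\mathcal B_{\ge0}$ be the closure of the set of points $y_{i_1}(a_1)\cdots y_{i_m}(a_m)\dot\tau\mathcal I$ with $a_j\geq0$ and $\tau\in\Omega$. It is stable under $T_{>0}$. It is also stable under $\mathcal U_{\ge0}$, because
$$x_i(a)y_j(b)\in y_j(\mathbb R_{>0})\,T_{>0}\,x_i(\mathbb R_{>0})\qquad(a,b>0).\tag{2}$$
Put $R^{>0}_{v,w}=R_{v,w}\cap\mathcal B_{\ge0}$. This set is empty unless $v\le w$. For $v\le w$ we use the following results of Bao and He.

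* **(F1)** [BH2, Theorems B and D, with $J=\emptyset$]. The set $R^{>0}_{v,w}$ is a connected component of $R_{v,w}$ and a cell of dimension $\ell(w)-\ell(v)$. Its closure is $\bigcup_{v\le v'\le w'\le w}R^{>0}_{v',w'}$. This closure is a closed ball with interior $R^{>0}_{v,w}$.
* **(F2)** [BH2, Theorem A]. If $v\le x\le w$, then $R^{>0}_{v,w}$ lies in the translated big cell $\dot x\,\mathcal I^-\mathcal I/\mathcal I$.
* **(F3)** (The Marsh–Rietsch parametrization [MR, BH1].) A reduced expression $w=s_{i_1}\cdots s_{i_m}\tau$ gives an injection $(\mathbb R^\times)^{\ell(w)-\ell(v)}\to R_{v,w}$ of the form $a\mapsto g_1\cdots g_m\dot\tau\mathcal I$. Each $g_j$ is either $\dot s_{i_j}$ or $y_{i_j}$ evaluated at its own coordinate of $a$. The positive orthant maps onto $R^{>0}_{v,w}$. If $v=\tau$, no factor $\dot s_{i_j}$ occurs.

A *sign automorphism* is an element of the group generated by $t\mapsto-t$ and by conjugation by $T[2]$. It acts on the parameters in (F3) by changing signs. Therefore:

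* **(F4)** If $\sigma$ is a sign automorphism and both $b$ and $\sigma b$ lie in $\mathcal B_{\ge0}$, then $\sigma b=b$.

Let $\mathcal U^{(m)}_{\ge0}$ be the set of products of at most $m$ generators $x_i(a)$ with $a\ge0$. Put $U_w=\mathcal U\cap\dot w\,\mathcal U^-\dot w^{-1}$. This group acts simply transitively on $X_w$. The next lemma is a form of the positivity of the twist map of [FZ].

**Lemma 2.1.** *If $w=s_{i_1}\cdots s_{i_m}$ is reduced and all $b_j>0$, then $y_{i_1}(b_1)\cdots y_{i_m}(b_m)\in U_w\,\dot w\,T_{>0}\,\mathcal U^{(m)}_{\ge0}$.*

*Proof.* Write $w=w's_i$ with $i=i_m$. By induction and (2), the product lies in $U_{w'}\dot w'y_i(b)T_{>0}\mathcal U^{(m-1)}_{\ge0}$ for some $b>0$. Now use $y_i(b)=x_i(1/b)\dot s_i\alpha_i^\vee(b)x_i(1/b)$. ∎

**Lemma 2.2.** *Each $\tau\in\Omega$ has a lift with $\dot\tau x_i(a)\dot\tau^{-1}=x_{\tau(i)}(a)$ for all $i\in I\cup\{0\}$.*

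*Proof.* Any lift satisfies this up to rescaling $a$ by constants. Since $G$ is adjoint, multiplying the lift by an element of $T$ makes the constants equal to $1$ whenever $\tau(i)\ne0$. Let $c$ be the remaining constant.

Then $\mathrm{Ad}\,\dot\tau$ sends $E(t)=\sum_{i\in I}e_i+te_{-\theta}$ to $E(ct)$. By Kostant's theory of cyclic elements [Ko], the basic invariant polynomial of highest degree takes the value $Ct$ on $E(t)$, with $C\ne0$. Hence $c=1$. ∎

We use these lifts from now on.

### 2.2. Two lemmas on alcoves

In the first lemma (compare [AK]), $s_0$ acts linearly, as $s_\theta$. The lemma applies equally to weights.

**Lemma 2.3.** *Any coweight $\nu$ can be carried to any $\nu'\in W\nu$ by steps $\eta\mapsto s_i\eta$ with $i\in I\cup\{0\}$ and $\langle\alpha_i,\eta\rangle\le0$.*

*Proof.* Choose $x\in W_{\rm aff}$ whose linear part sends $\nu$ to $\nu'$. After multiplying $x$ by a translation, we may assume that $x^{-1}\mathbf a$ lies in a Weyl chamber whose closure contains $\nu$.

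Let $x=s_{i_m}\cdots s_{i_1}$ be reduced. The affine root $s_{i_1}\cdots s_{i_{j-1}}\tilde\alpha_{i_j}$ is positive, so its constant term is nonnegative. It is negative on $x^{-1}\mathbf a$. Hence its linear part is negative on that chamber, and so is nonpositive on $\nu$. This is the required inequality at step $j$. ∎

The second lemma is in the spirit of the acute cones of [HN].

**Lemma 2.4.** *If $f\in\mathrm{Adm}(\mu)$ and $s_if<f$, then there is $\lambda\in W\mu$ with $f\le t_\lambda$ and $\langle\alpha_i,\lambda\rangle\le0$.*

*Proof.* We first show that for each $x\in W_{\rm aff}$ there is $\lambda\in W\mu$ with
$$xf\le xt_\lambda,\qquad \ell(xt_\lambda)=\ell(x)+\ell(t_\lambda).\tag{3}$$
This is clear for $x=1$. Suppose $\lambda$ works for $x$, and let $s_jx>x$. If $s_jxt_\lambda>xt_\lambda$, then $\lambda$ also works for $s_jx$.

Otherwise $s_jxf\le xt_\lambda$, by the lifting property. Let $\bar\beta$ be the linear part of the positive affine root $\beta=x^{-1}\tilde\alpha_j$. The root $t_\lambda^{-1}\beta=\beta+\langle\bar\beta,\lambda\rangle$ is negative, so $m=-\langle\bar\beta,\lambda\rangle>0$. Thus $xt_\lambda\beta=\tilde\alpha_j+m$ is positive, and
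$$xt_\lambda<xt_\lambda s_\beta=s_jx\,t_{\lambda'},\qquad\lambda'=s_{\bar\beta}\lambda.$$
Since $\ell(t_{\lambda'})=\ell(t_\lambda)$, the lengths on the right add. So $\lambda'$ works for $s_jx$, which proves (3).

Now draw a generic ray that starts in $f\mathbf a$ and passes through $\mathbf a$. Since $s_if<f$, the function $\tilde\alpha_i$ increases along it. Choose $x$ so that $x^{-1}\mathbf a$ contains a point of the ray where $\tilde\alpha_i>1$. No wall separates $\mathbf a$ from both $f\mathbf a$ and $x^{-1}\mathbf a$, so $\ell(xf)=\ell(x)+\ell(f)$.

Take $\lambda$ as in (3). Both products are length-additive, so we may cancel $x$ to get $f\le t_\lambda$. The wall $\tilde\alpha_i=1$ separates $\mathbf a$ from $x^{-1}\mathbf a$. By (3), it does not separate $\mathbf a$ from $\mathbf a+\lambda$. Hence $\langle\alpha_i,\lambda\rangle\le0$. ∎

## 3. Proof of Theorem 1

Fix $i\in I$. For an integer $M>0$, put $\nu=M\rho^\vee$ and
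$$\mathcal K_M=\{r\in\mathbb R[[t]]:\ y_i(tr)\,t^{-\nu}\mathcal I\in\mathcal B_{\ge0}\}.$$
The map $r\mapsto y_i(tr)t^{-\nu}\mathcal I$ embeds $\mathbb R[[t]]/(t^M)$ in $X_{t_\nu}$. The set $\mathcal K_M$ is closed and stable under positive scalars. By (F4), if two of the series $\pm r(\pm t)$ lie in $\mathcal K_M$, then they agree modulo $t^M$.

**Step 1: ratios of minors lie in $\mathcal K_M$.** Let $u\in\mathcal U_{\ge0}$. Since $u(0)\in B$, there is a Gauss decomposition $u=nb$ over $\mathbb R[[t]]$, with $n$ lower unipotent, $n(0)=1$ and $b\in B(\mathbb R[[t]])$. Write the $-\alpha_i$ coordinate of $n$ as $tr_u$. Then
$$t\,r_u=\pm\Delta_{s_i\varpi_i,\varpi_i}(u)/\Delta_{\varpi_i,\varpi_i}(u).$$

The element $b$ fixes the point $t^{-\nu}\mathcal I\in\mathcal B_{\ge0}$. So $nt^{-\nu}\mathcal I=ut^{-\nu}\mathcal I$ lies in $\mathcal B_{\ge0}$. Act by the cocharacter $-\sum_{j\ne i}\varpi_j^\vee$ and let its positive parameter tend to $0$. This removes the other coordinates of $n$. Hence $r_u\in\mathcal K_M$ for every $M$.

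**Step 2: a deformation principle.** For coprime $P,Q\in\mathbb R[t]$ with $Q(0)\ne0$, put
$$D(P,Q)=\max(2\deg P+1,\,2\deg Q).$$
We claim that *along a continuous path of such pairs with constant $D<M$, membership of $P/Q$ in $\mathcal K_M$ is constant.* By (F1), it suffices to show that the Birkhoff cell of $y_i(tP/Q)t^{-\nu}\mathcal I$ depends only on $D$.

Let $\Theta:SL_2\to G$ be the homomorphism over $\mathbb R[t^{\pm1}]$ with
$$\Theta\begin{pmatrix}1&c\\0&1\end{pmatrix}=y_i(tc),\qquad\Theta\begin{pmatrix}1&0\\c&1\end{pmatrix}=x_i(c/t).$$
Choose polynomials $P_1,Q_1$ with $P_1Q-tQ_1P=1$, and set
$$g=\begin{pmatrix}P_1&P\\tQ_1&Q\end{pmatrix}=\begin{pmatrix}1&P/Q\\0&1\end{pmatrix}\begin{pmatrix}1/Q&0\\tQ_1&Q\end{pmatrix}.$$
The last factor maps into $B(\mathbb R[[t]])$, so our point is $\Theta(g)t^{-\nu}\mathcal I$. Let $d=\lfloor D/2\rfloor$. According as $D$ is even or odd, put
$$k=\begin{pmatrix}t^d/Q&Pt^{-d}\\0&Qt^{-d}\end{pmatrix},\ \ e=\begin{pmatrix}t^{-d}&0\\0&t^d\end{pmatrix}\qquad\text{or}\qquad k=\begin{pmatrix}Pt^{-d}&0\\Qt^{-d}&t^d/P\end{pmatrix},\ \ e=\begin{pmatrix}0&t^d\\-t^{-d}&0\end{pmatrix}.$$
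Then $\Theta(k)\in\mathcal I^-$, and $ke$ has the same second column as $g$. So $\Theta(g)=\Theta(k)\Theta(e)x_i(c)$ for some $c\in\mathbb K$.

Write $c=c_-+c_+$ with $c_+\in t^{-M}\mathbb R[t]$ and $c_-\in t^{-M-1}\mathbb R[[t^{-1}]]$. We have $t^\nu x_i(c_+)t^{-\nu}\in\mathcal I$. Since $M>2d$, we also have $\Theta(e)x_i(c_-)\Theta(e)^{-1}\in\mathcal I^-$. Thus $\Theta(g)t^{-\nu}\in\mathcal I^-\Theta(e)t^{-\nu}\mathcal I$, which proves the claim.

**Step 3: location of poles.** Let $r=P/Q\in\mathcal K_M$ with $D(P,Q)<M$, and let $\zeta$ be a pole of $r$. We show that $\zeta$ is real and that one of the two series $\pm1/(1-\mathrm{sgn}(\zeta)t)$ lies in $\mathcal K_M$.

By Step 2 we may perturb $Q$ slightly, keeping its degree. So it suffices to treat squarefree $Q$. Let $c/(1-t/\zeta)$ be the polar part at $\zeta$. We may vary $c$ through nonzero values, keeping it real if $\zeta$ is real and varying the conjugate term with it otherwise. This preserves coprimality and $D$, so it keeps $r$ in $\mathcal K_M$.

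Suppose $\zeta$ is not real. Move $c$ to $\pm s$, divide by $s$, and let $s\to+\infty$. Then $\mathcal K_M$ contains both series
$$\pm\Big(\frac1{1-t/\zeta}+\frac1{1-t/\bar\zeta}\Big).$$
Their constant terms differ, which contradicts (F4).

So $\zeta$ is real. The same scaling shows that $\mathrm{sgn}(c)/(1-t/\zeta)\in\mathcal K_M$, and Step 2 lets us move $\zeta$ to $\mathrm{sgn}(\zeta)$.

By (F4), at most one of the four series $\pm1/(1\pm t)$ lies in $\mathcal K_M$. Given two elements of $\mathcal U_{\ge0}$, we can choose $M$ large enough for both. Hence all poles of all the functions $r_u$ lie on one open half-line. We call it $-\varepsilon_i\mathbb R_{>0}$.

**Step 4: the principal minor.** In this step, work in the complex simply connected group. The common zero set $\mathcal Z$ of $\Delta_{\varpi_i,\varpi_i}$ and $\Delta_{s_i\varpi_i,\varpi_i}$ is stable under left multiplication by $B^-$. It has codimension at least two: the zero set of the first minor is the irreducible divisor $\overline{B^-\dot s_iB}$, and the second minor is nonzero at $\dot s_i$.

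Hence $\bigcup_{t\in\mathbb C}\mathcal Z\,u(t)^{-1}$ is constructible, left $B^-$-stable and not dense. Its intersection with the upper unipotent group is therefore not dense in that group. So there are constant loops $u'\in\mathcal U_{\ge0}$, arbitrarily close to $1$, for which the two minors of $u'u(t)$ have no common root.

For such $u'$, every root of $\Delta_{\varpi_i,\varpi_i}(u'u(t))$ is a pole of $r_{u'u}$. Letting $u'\to1$ proves the theorem for $\gamma=\gamma'=\varpi_i$, by Hurwitz's theorem.

**Step 5: the other minors.** If $\langle\gamma',\alpha_j^\vee\rangle=-m\le0$, then
$$\lim_{a\to+\infty}a^{-m}\Delta_{\gamma,\gamma'}(ux_j(a))$$
is a nonzero monomial in $t$ times $\Delta_{\gamma,s_j\gamma'}(u)$. Likewise, using $x_j(a)u$, we can replace $\gamma$ by $s_j\gamma$ when $\langle\gamma,\alpha_j^\vee\rangle\ge0$. By Hurwitz's theorem the assertion passes to these limits. By Lemma 2.3, applied to $\gamma'$ and to $-\gamma$, we reach every pair. ∎

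## 4. Charts

The charts below generalize Snider's isomorphism for the Grassmannian [Sn]; see also [GKL2, §7].

For a coweight $\nu$, let $P_\nu$ be the parabolic subgroup with roots $\langle\alpha,\nu\rangle\ge0$. Let $N_\nu$ be the unipotent subgroup with roots $\langle\alpha,\nu\rangle<0$. Let $\mathcal O$ be the conjugation-invariant part of $\prod_{z\in S}\mathbb C[[t-z]]$.

For $\lambda=w\mu$ put $\lambda_z=w\mu_z$. This does not depend on the choice of $w$. Let $p_\lambda\in Y$ be the point represented by
$$h_\lambda=\prod_z(1-t/z)^{-\lambda_z},$$
and put $Y_\lambda=N_\lambda(\mathcal O)p_\lambda$.

The group $P_{\lambda_z}(\mathbb C[[t-z]])$ fixes the $z$-component of $p_\lambda$. The open orbit in the $z$-factor fibres over $G/P_{\lambda_z}$, and $Y_\lambda$ is the real locus of the preimage of the big cells. So $Y_\lambda$ is open in $Y$, and for $u\in\mathcal I$,
$$up_\lambda\in Y_\lambda\iff u(z)\in N_{\lambda_z}P_{\lambda_z}\ \text{ for all }z\in S.\tag{4}$$
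The Levi factor of $P_\lambda$ normalizes $N_\lambda$, and its $\mathcal O$-points fix $p_\lambda$. Hence
$$\langle\alpha_i,\lambda\rangle\le0\quad\Longrightarrow\quad x_i(\mathbb R)Y_\lambda=Y_\lambda.\tag{5}$$

Put $U_\lambda=U_{t_\lambda}$. For each root $\alpha$ of $N_\lambda$ let $d_\alpha=-\langle\alpha,\lambda\rangle$. Then $U_\lambda$ consists of the ordered products $\prod x_\alpha(n_\alpha)$ with $n_\alpha\in\mathbb R[t]_{<d_\alpha}$ for $\alpha>0$ and $n_\alpha\in t\,\mathbb R[t]_{<d_\alpha}$ for $\alpha<0$.

The stabilizer of $p_\lambda$ in $N_\lambda(\mathcal O)$ is $\prod x_\alpha(\alpha(h_\lambda)\mathcal O)$. Here $\alpha(h_\lambda)$ is a polynomial of degree $d_\alpha$ with all its roots in $S$. So the allowed $n_\alpha$ map bijectively onto $\mathcal O/\alpha(h_\lambda)\mathcal O$. By induction along the central series of $N_\lambda$ defined by $d_\alpha$, the Lie group $U_\lambda$ acts simply transitively on $Y_\lambda$.

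Expand at infinity:
$$h_\lambda=k_0\,t^{-\lambda}c,\qquad k_0=\prod_z(1-z/t)^{-\lambda_z}\in\mathcal U^-,\qquad c\in T.$$
Let $\widehat N=N_\lambda(\mathbb K)\cap t^{-\lambda}\mathcal U^-t^\lambda$ and $\widehat N^-=N_\lambda(\mathbb K)\cap\mathcal U^-$. The same induction gives a unique factorization $\widehat N=\widehat N^-U_\lambda$. Both $\widehat N$ and $\widehat N^-$ are normalized by $k_0$.

For $n\in U_\lambda$, define $n^\sharp\in U_\lambda$ by $k_0^{-1}nk_0\in\widehat N^-n^\sharp$. The map $n\mapsto n^\sharp$ is polynomial. So is its inverse, which is obtained by using $k_0^{-1}$ in place of $k_0$. We have
$$n\,h_\lambda=k(n)\,n^\sharp\,t^{-\lambda}c,\qquad k(n)\in\mathcal U^-,\tag{6}$$
and the coefficients of $k(n)$ depend polynomially on $n$. This proves the following lemma.

**Lemma 4.1.** *The map $\psi_\lambda:Y_\lambda\to X_{t_\lambda}$, $np_\lambda\mapsto n^\sharp t^{-\lambda}\mathcal I$, is a $T$-equivariant homeomorphism. It maps $Y_\lambda\cap Y^f$ onto $R_{f,t_\lambda}$.*

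Let $\tau\in\Omega$ be the minimum of $\mathrm{Adm}(\mu)$, and let $L=\ell(t_\mu)=\langle2\rho,\mu\rangle$. Put
$$Z_\lambda=\psi_\lambda^{-1}(\mathcal B_{\ge0}),\qquad C_\lambda=Z_\lambda\cap Y^\tau.$$
By (F1), $Z_\lambda$ is the closure of $C_\lambda$ in $Y_\lambda$. It contains $p_\lambda$.

## 5. The nonnegative parts of the charts agree

Consider the following condition on a datum:
$$\mathcal U_{\ge0}\,p_\lambda\subset Y_\lambda\quad\text{for all }\lambda\in W\mu.\tag{N}$$

Every positive datum satisfies (N). Indeed, for $\lambda=w\mu$, condition (4) says that $\Delta_{w\varpi_i,w\varpi_i}(u(z))\ne0$ whenever $\langle\alpha_i,\mu_z\rangle>0$. These polynomials have constant term $1$, so Theorem 1 applies.

**Proposition 5.1.** *If (N) holds, then $\mathcal U_{\ge0}\,p_\lambda\subset Z_\lambda$.*

*Proof.* Let $p\in Z_\lambda$, and suppose that $p(a)=x_i(a)p$ lies in $Y_\lambda$ for $0\le a\le a_1$. It suffices to show that $p(a_1)\in Z_\lambda$. Since $Y_\lambda$ is open and $C_\lambda$ is dense in $Z_\lambda$, we may assume $p\in C_\lambda$.

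Let $\mathcal P=\mathcal I^-\cup\mathcal I^-\dot s_i\mathcal I^-$. This parahoric subgroup has Levi quotient $\langle T,x_i,y_i\rangle$, and $\mathcal P\cap\mathcal I=Tx_i(\mathbb R)$. We get a $\mathcal P$-equivariant map
$$\xi:\mathcal P\dot\tau\mathcal I/\mathcal I\to\mathbb{RP}^1,\qquad\xi(\dot\tau\mathcal I)=\infty.$$
Here $x_i(a)$ acts by $\xi\mapsto\xi+a$. The group $\mathcal U^-$ acts through its $y_i$-coordinate $b$, by $\xi\mapsto\xi/(1+b\xi)$. The domain of $\xi$ is the union of the Birkhoff cells of $\tau$ and $s_i\tau$, and the second cell is $\{\xi=0\}$. By (F3), $\xi$ takes values in $(0,\infty]$ on $R^{>0}_{\tau,t_\lambda}$.

Let $A$ represent $p$. Then $x_i(a)A$ represents $p(a)$. If $p(a)$ has type $\tau$ for all $a\in[0,a_1]$, then (F1) gives $p(a_1)\in C_\lambda$.

Otherwise $\xi(x_i(a)A\mathcal I)=a-a_0$ for some $a_0\in(0,a_1]$. By (F1), $p(a)\in C_\lambda$ for $0\le a<a_0$. By (6),
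$$\xi\big(\psi_\lambda(p(a))\big)=\frac{a-a_0}{1+b(a)(a-a_0)}$$
for a continuous function $b$ on $[0,a_1]$. This is negative for $a$ slightly smaller than $a_0$, a contradiction. ∎

The converse inclusion comes from inverting representatives.

**Proposition 5.2.** *If (N) holds, then $C_\lambda\subset\mathcal U^{(L)}_{\ge0}\,p_\lambda$.*

*Proof.* Let $\mathsf h$ be the Coxeter number. Define
$$A^\iota(t)=\rho^\vee(-1)\,A\big((-1)^{\mathsf h}t\big)^{-1}\rho^\vee(-1).$$
This is the loop version of the involutive anti-automorphism $\iota$ of [FZ]. It fixes every $x_i(a)$, including $x_0(a)$. It preserves $T$, $\mathcal I$, $\mathcal I^-$ and $\mathcal U^{(L)}_{\ge0}$.

Define the dual datum by $z^*=(-1)^{\mathsf h}z$ and $\mu^*_{z^*}=-w_0\mu_z$, and mark its objects with a star. Then $h_\lambda^\iota=h^*_{-\lambda}$, $\tau^*=\tau^{-1}$ and $L^*=L$. The element $u^\iota(z^*)$ is $T$-conjugate to $u(z)^{-1}$, and $(N_\nu P_\nu)^{-1}=N_{-\nu}P_{-\nu}$. So by (4) the dual datum also satisfies (N).

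Each point of type $\tau$ has a representative in $\mathcal I^-\dot\tau$. It is unique up to right multiplication by $\mathcal I\cap\mathcal I^-=T$.

*Claim. If $A\in\mathcal I^-\dot\tau$ represents a point of $T\cdot C_\lambda$, then $A^\iota\in T\,\mathcal U^{(L)}_{\ge0}\,h^*_{-\lambda}\,\mathcal I$.*

We may assume that $A$ represents a point $np_\lambda\in C_\lambda$, with $n\in U_\lambda$. Write $t_\lambda=w\tau$ with $w\in W_{\rm aff}$. By (F3), $n^\sharp t^{-\lambda}\mathcal I=g\dot\tau\mathcal I$, where $g\in\mathcal U^-$ is a product as in Lemma 2.1. That lemma gives
$$g=n'\dot w\,a\,v',\qquad n'\in U_w=U_\lambda,\quad a\in T,\quad v'\in\mathcal U^{(L)}_{\ge0}.$$
Since $U_\lambda$ acts freely on $X_{t_\lambda}$, we have $n'=n^\sharp$.

Write $t^{-\lambda}c=\dot wa\dot\tau c'$ with $c'\in T$. Put $v=\dot\tau^{-1}v'\dot\tau$, which lies in $\mathcal U^{(L)}_{\ge0}$ by Lemma 2.2. By (6),
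$$n\,h_\lambda\,c'^{-1}v=k(n)\,g\,\dot\tau\in\mathcal I^-\dot\tau.$$
By uniqueness, $A\in nh_\lambda c'^{-1}vT$. Applying $\iota$ proves the claim.

Now let $p\in C_\lambda$, with representative $A\in\mathcal I^-\dot\tau$. By the claim and Proposition 5.1 for the dual datum, $A^\iota$ represents a point of $T\cdot Z^*_{-\lambda}$. Since $A^\iota\in\mathcal I^-\dot\tau^{-1}$, this point lies in $T\cdot C^*_{-\lambda}$.

Apply the claim to $A^\iota$ and the dual datum. It gives $A\in T\,\mathcal U^{(L)}_{\ge0}h_\lambda\mathcal I$. The group $T_{>0}$ normalizes $\mathcal U^{(L)}_{\ge0}$ and fixes $p_\lambda$. So $p=\sigma p'$ with $\sigma\in T[2]$ and $p'\in\mathcal U^{(L)}_{\ge0}p_\lambda\subset Z_\lambda$. By Lemma 4.1 and (F4), $p=p'$. ∎

From now on the datum is positive.

**Proposition 5.3.** *We have $Y_{\ge0}\cap Y_\lambda=Z_\lambda$ and $Y_{\ge0}=\overline{C_\lambda}$ for every $\lambda\in W\mu$. Moreover, the charts $Y_\lambda$ cover $Y_{\ge0}$.*

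*Proof.* Suppose $\langle\alpha_i,\lambda\rangle\le0$. Then $y_i(\mathbb R)$ fixes $p_\lambda$, and an $SL_2$ computation gives $x_i(a)p_\lambda=y_i(1/a)p_{s_i\lambda}$. This tends to $p_{s_i\lambda}$ as $a\to+\infty$. By Lemma 2.3, $\overline{\mathcal U_{\ge0}p_\lambda}=Y_{\ge0}$ for every $\lambda$. The first two assertions now follow from $C_\lambda\subset\mathcal U_{\ge0}p_\lambda\subset Z_\lambda$.

Let $p\in Y_{\ge0}$. Then $p=\lim u_mp_\mu$ with $u_m\in\mathcal U^{(L)}_{\ge0}$. The polynomial vectors $u_m(t)v_{\varpi_i}$ have bounded degree. After rescaling them and passing to a subsequence, they converge to nonzero polynomial vectors $F_i(t)$, for all $i\in I$.

For generic $t$, the lines $[F_i(t)]$ define a point of $G/B$. Hence there is $w\in W$ such that, for every $i$, the $v_{w\varpi_i}$-coordinate of $F_i$ is a nonzero polynomial. By Theorem 1 and Hurwitz's theorem, this polynomial does not vanish at $z$ when $\langle\alpha_i,\mu_z\rangle>0$.

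Put $\lambda=w\mu$. On a small disc around $z\in S$, the maps $t\mapsto u_m(t)P_{\mu_z}$ therefore converge uniformly to a holomorphic map into the cell $N_{\lambda_z}\dot wP_{\mu_z}/P_{\mu_z}$. For large $m$ we can write $u_m(t)\in n_m(t)\dot wP_{\mu_z}$, where the holomorphic maps $n_m$ take values in $N_{\lambda_z}$ and converge uniformly. Their jets at $z$ converge too. The $z$-component of $u_mp_\mu$ is that of $n_mp_\lambda$. Hence $p\in Y_\lambda$. ∎

## 6. Proof of Theorem 2

By Lemma 4.1 and Proposition 5.3,
$$\psi_\lambda:\ \Pi_f\cap Y_\lambda\ \xrightarrow{\ \sim\ }\ R^{>0}_{f,t_\lambda}.\tag{7}$$
The charts cover $Y_{\ge0}$, so $\Pi_f\ne\emptyset$ exactly when $f\in\mathrm{Adm}(\mu)$.

**Lemma 6.1.** *The set $\Lambda(p)=\{\lambda\in W\mu:p\in Y_\lambda\}$ is locally constant on $\Pi_f$.*

*Proof.* For $p\in Y_{\ge0}$ put
$$\Sigma_\lambda(p)=\{\chi\in\mathrm{Lie}\,T:\ \exp(s\chi)p\to p_\lambda\text{ as }s\to-\infty\}.$$
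This set is empty if $\lambda\notin\Lambda(p)$. If $p=np_\lambda$ with $n\in U_\lambda$, it is defined by the inequalities $\langle\alpha,\chi\rangle>0$ for the roots with $n_\alpha\ne0$. It is then an open cone containing $-\lambda$.

For fixed $p$ these cones are disjoint, and their union is dense. Indeed, for generic $\chi$ the limit exists and is a $T$-fixed point of $Y_{\ge0}$. That point lies in some chart $Y_\lambda$, so it is $p_\lambda$.

Next we show that for $p\in\Pi_f\cap Y_\lambda$ the cone $\Sigma_\lambda(p)$ depends only on $f$ and $\lambda$. Let $b=\psi_\lambda(p)$, and consider its orbit under the complex torus generated by $T$ and loop rotation. The fixed points in the orbit closure lie in the closed Richardson variety, so they belong to the interval $[f,t_\lambda]$. Every element of that interval occurs, by (F2), because a translated big cell is contracted to its centre by a cocharacter.

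Fix an equivariant projective embedding of the Schubert variety. The weight polytope of $b$ is the convex hull of the weights of these fixed points, so it does not depend on $p$. We have $\chi\in\Sigma_\lambda(p)$ exactly when $\chi$ attains its minimum on this polytope only at the weight of $t_\lambda$. This proves the assertion.

Finally, let $p'\in\Pi_f$ be close to $p$. Then $\Lambda(p')\supset\Lambda(p)$, because the charts are open. The cones $\Sigma_\lambda(p')=\Sigma_\lambda(p)$ with $\lambda\in\Lambda(p)$ already have dense union. No further nonempty open cone can be disjoint from them. So $\Lambda(p')=\Lambda(p)$. ∎

**Lemma 6.2.** *If $f\le t_\lambda$ with $\lambda\in W\mu$, then $\Pi_f\subset Y_\lambda$.*

*Proof.* By (7) and Lemma 6.1, it suffices to show that $\Pi_f$ is connected. We use induction on $\ell(f)$. The set $\Pi_\tau$ is connected because it contains the dense connected subset $C_\mu$.

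If $f\ne\tau$, choose $i$ with $s_if<f$. By Lemma 2.4 there is $\lambda'$ with $f\le t_{\lambda'}$ and $\langle\alpha_i,\lambda'\rangle\le0$. By (1) and the induction hypothesis,
$$x_i(1)\Pi_f\subset\Pi_{s_if}\subset Y_{\lambda'}.$$
By (5), $\Pi_f\subset Y_{\lambda'}$. So $\Pi_f$ is connected, by (7). ∎

*Proof of Theorem 2.* By (7) and Lemma 6.2, $\Pi_f\cong R^{>0}_{f,t_\lambda}$ whenever $f\le t_\lambda$. The set $\Pi_f$ is closed in $Y^f$ by definition, and open in $Y^f$ by (F1). This proves part 1.

If $f\not\le t_\lambda$, then $\overline{\Pi_f}\cap Y_\lambda$ is empty. If $f\le t_\lambda$, then (F1) gives
$$\psi_\lambda\big(\overline{\Pi_f}\cap Y_\lambda\big)=\bigcup_{f\le g\le t_\lambda}R^{>0}_{g,t_\lambda}.\tag{8}$$
Together with Lemma 6.2, this proves part 2.

The right side of (8) is an open subset of the closed ball $\overline{R^{>0}_{f,t_\lambda}}$, and it contains the interior of that ball. Hence $\mathcal M=\overline{\Pi_f}$ is a compact topological manifold with boundary, with interior $\Pi_f\cong\mathbb R^d$.

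As in [GKL2] and [BH2], we finish with the Poincaré conjecture. The case $d\le1$ is clear, so let $d\ge2$. By Brown's collar theorem, the sets $\partial\mathcal M\times(0,\epsilon)$ form a basis of neighbourhoods of infinity in $\mathbb R^d$. So do the complements of round balls. Within each of these two systems, the inclusions are homotopy equivalences. Interleaving the systems shows that $\partial\mathcal M$ is homotopy equivalent to $S^{d-1}$.

By the topological Poincaré conjecture, which is known in all dimensions, $\partial\mathcal M\cong S^{d-1}$. A compact manifold whose boundary is a sphere and whose interior is an open ball is a closed ball; see [GKL2, §3.2] or [BH2, §2]. This proves part 3. Finally, $Y_{\ge0}=\overline{\Pi_\tau}$. ∎

## 7. Type A

Let $G=PGL_n$ with $n\ge2$, and take $x_i(a)=1+aE_{i,i+1}$ and $x_0(a)=1+atE_{n,1}$. In the standard basis of $\bigwedge^k\mathbb R^n$, the matrix entries of these generators are polynomials in $(-1)^{k-1}t$ with nonnegative coefficients. So we may take $\varepsilon_k=(-1)^{k-1}$.

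### 7.1. Products of Grassmannians

Take $\mu_z=\varpi_{k_z}^\vee$ and put $K=\sum_zk_z$. We allow the trivial factors $k_z\in\{0,n\}$. A point of $Y$ is then a family of subspaces $V_z\in\mathrm{Gr}(k_z,\mathbb C^n)$ with $V_{\bar z}=\overline{V_z}$. A loop $u$ acts on $V_z$ by $u(z)$. The point $p_\mu$ has $V_z=\langle e_1,\dots,e_{k_z}\rangle$.

Extend each vector of $V_z$ to a sequence $(c_j)_{j\in\mathbb Z}$ by the rule $c_{j+n}=zc_j$. Let $\widetilde V\subset\mathbb R^{\mathbb Z}$ be the space of real points of the sum of these spaces of sequences. It has dimension $K$. Let $v_j\in\widetilde V^*$ be the $j$-th coordinate. Identify $W_{\rm aff}\tau$ with the set of $n$-periodic affine permutations of average shift $K$.

**Lemma 7.1.** *The type of $(V_z)_z$ is given by*
$$f(a)=\min\{b\ge a:\ v_a\in\mathrm{span}(v_{a+1},\dots,v_b)\}.$$

*Proof.* Put $te_j=e_{j-n}$, so that $\dot fe_j=e_{f(j)}$. Lift a representative to $A\in GL_n(\mathbb R[t,1/q])$ so that $\mathcal L=A\,\mathbb R[t^{\pm1}]^n$ consists of the real vectors of the form
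$$m+\sum_z\frac{c_z}{1-t/z},\qquad m\in\mathbb R[t^{\pm1}]^n,\quad c_z\in V_z.$$
For $l\in\mathcal L$, let $l^0,l^\infty\in\mathbb R^{\mathbb Z}$ be its expansions at $0$ and at $\infty$. The map $l\mapsto l^0-l^\infty$ sends $\mathcal L$ onto $\widetilde V$, and its kernel consists of the finitely supported sequences.

For $a<b$, this map restricts to an isomorphism
$$\{l:\ \mathrm{supp}\,l^0\le a,\ \mathrm{supp}\,l^\infty\ge b\}\ \cong\ \{c\in\widetilde V:\ c_j=0\text{ for }a<j<b\}.$$
Since $A(0)$ is upper triangular and $A\in\mathcal I^-\dot f\mathcal I$, the left side has dimension $\#\{j\le a:f(j)\ge b\}$.

Taking $b=a+1$ and comparing with the average shift $K$ gives $f(j)\ge j$ for all $j$. Comparing the dimensions for $a$ and $a-1$ shows that $v_a\in\mathrm{span}(v_{a+1},\dots,v_{b-1})$ if and only if $f(a)<b$. ∎

This is the rule that assigns a bounded affine permutation to a point of a Grassmannian [KLS]. Theorem 2 now gives the following.

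**Corollary 7.2.** *Let $0<k_1,\dots,k_r<n$, and let $z_1,\dots,z_r$ be distinct real numbers with $(-1)^{k_j-1}z_j>0$. Then*
$$Y_{\ge0}\subset\prod_j\mathrm{Gr}(k_j,n)_{\ge0}$$
*is a full-dimensional regular CW ball. Its cells are cut out by the rank conditions of Lemma 7.1, and its face poset is the reverse of $\mathrm{Adm}(\sum_j\varpi_{k_j}^\vee)$. When $r=\omega$ and all $k_j=k$, this is the reverse of the cell poset of $X(k,n,\omega)$.*

For example, let $n=r=2$ and $0<z_1<z_2$, and write the two lines as $[1:a_1]$ and $[1:a_2]$. Then $Y_{\ge0}$ is the closure in $\mathbb{RP}^1\times\mathbb{RP}^1$ of the region $a_1<a_2<(z_2/z_1)a_1$. It is a bigon, and its five cells correspond to the five elements of $\mathrm{Adm}(2\varpi_1^\vee)$.

### 7.2. Cyclic symmetry loci

Let $N=\omega n$ and $0<K<N$. Identify $\mathbb R^N$ with the space of sequences satisfying $c_{j+N}=(-1)^{K-1}c_j$, and let $\varrho$ be the shift. Fraser's locus $F$ is the set of $\varrho^n$-stable points of $\mathrm{Gr}(K,N)_{\ge0}$.

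**Corollary 7.3.** *The locus $F$, decomposed by its intersections with positroid cells, is $Y_{\ge0}$ for a positive datum. In particular, it is a regular CW complex.*

*Proof.* Let $\mathsf M=\{-\frac{K-1}2,-\frac{K-3}2,\dots,\frac{K-1}2\}$. By [GKL1], the flow $\exp(s(\varrho+\varrho^{-1}))$ maps $\mathrm{Gr}(K,N)_{\ge0}$ into $\mathrm{Gr}(K,N)_{>0}$ for $s>0$. As $s\to\infty$ it contracts this space to one totally positive point, whose complexification is spanned by the sequences $(e^{2\pi\sqrt{-1}\,mj/N})_j$ with $m\in\mathsf M$. The flow commutes with $\varrho$. So $F_{>0}=F\cap\mathrm{Gr}(K,N)_{>0}$ is connected and dense in $F$.

Decompose each point of $F$ into eigenspaces of $\varrho^n$. By connectedness their dimensions are constant, so they equal
$$k_z=\#\{m\in\mathsf M:\ e^{2\pi\sqrt{-1}\,m/\omega}=z\}.$$
This embeds $F$ in the corresponding $Y$, with $\widetilde V$ equal to the given subspace. The symmetry $m\mapsto-m$ shows that $k_{-1}$ is even and that $k_1$ is odd or zero. Hence the datum is positive. By Lemma 7.1, the type of a point of $F$ is its bounded affine permutation.

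The element $x_i(a)$ acts by $c_j\mapsto c_j+ac_{j+1}$ for all $j\equiv i\pmod n$. For $a\ge0$ this preserves $F$. Apply $\exp(s\sum_{i=1}^{n-1}E_{i,i+1})\in\mathcal U_{\ge0}$ to a point of $F$ and let $s\to\infty$. Each $V_z$ tends to $\langle e_1,\dots,e_{k_z}\rangle$, the only invariant subspace of its dimension. So $p_\mu\in F$, and therefore $Y_{\ge0}\subset F$.

It follows that $\Pi_\tau\subset F_{>0}\subset Y^\tau$. The set $F_{>0}$ is connected and $\Pi_\tau$ is a connected component of $Y^\tau$, so they are equal. Taking closures gives $F=Y_{\ge0}$. ∎

For $\omega=1$ this identifies $Y_{\ge0}$ with $\mathrm{Gr}(K,n)_{\ge0}$ and its positroid cells. So the duality of [FLP1] is the case $G=PGL_n$, $\mu=\varpi_k^\vee$ of Theorem 2.
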